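\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}

\title[Closed-form codes on the TVZ bound]{Closed-form codes on the Tsfasman-Vl\u{a}du\c{t}-Zink bound via automorphism groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\F{\mathbb{F}}
\def\mG{\mathcal{G}}
\def\mH{\mathcal{H}}
\def\mL{\mathcal{L}}
\def\mP{\mathcal{P}}
\def\Gal{{\rm Gal}}
\def\Tr{{\rm Tr}}
\def\SL{{\rm SL}}
\def\ord{{\rm ord}}
\def\res{{\rm res}}
\newcommand{\Ga}{\alpha}
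\newcommand{\Gb}{\beta}
\newcommand{\Gg}{\gamma}
\newcommand{\Gs}{\sigma}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
Algebraic geometry codes have been known since 1982 to exceed the Gilbert-Varshamov bound. However, their generator matrices are obtained by computing Riemann-Roch spaces, at a cost which is a power of the length. In this paper, we give a closed formula for generator and parity-check matrices of codes attaining the Tsfasman-Vl\u{a}du\c{t}-Zink bound over finite fields of square order. The formula comes from Riemann-Roch bases which are unions of orbits of an automorphism group, and any entry of a matrix of length $n$ can be computed in time polynomial in $\log n$. In particular, strongly explicit codes exceed the Gilbert-Varshamov bound for every square prime power $q\ge 49$.
\end{abstract}

\maketitle

\section{Introduction}
Since the work of Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ82}, much effort has gone into making asymptotically good algebraic geometry codes explicit \cite{KTV84,MV84,GS95,GS96,VH97,SAK01,NOQ12}. Simple equations for the curves are now available. The same cannot be said of the codes, because bases of the Riemann-Roch spaces have to be found by an algorithm. This is in contrast with Reed-Solomon codes, whose generator matrices can be written down entry by entry. The purpose of this paper is to do the same for codes on the Tsfasman-Vl\u{a}du\c{t}-Zink bound.

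\subsection{Strongly explicit codes and some bounds}
Let $\F_q$ be the finite field with $q$ elements. A linear code over $\F_q$ of length $n$, dimension $k$ and minimum distance $d$ is called an $[n,k,d]_q$-code. Its rate is $R=k/n$ and its relative distance is $\delta=d/n$. We always keep $q$ fixed and let $n$ grow. The following standard notion makes precise what it means to write a code down.

\begin{defn}
A family of linear codes over $\F_q$ is called strongly explicit if the codes have generator matrices with the following property. Given the length $n$, a row index and a column index, a deterministic algorithm computes the corresponding entry in time polynomial in $\log n$.
\end{defn}

Random linear codes attain the asymptotic Gilbert-Varshamov bound
\begin{equation}\label{eq:GV}
R\ge 1-H_q(\delta),
\end{equation}
where $H_q(\delta)=\delta\log_q(q-1)-\delta\log_q\delta-(1-\delta)\log_q(1-\delta)$. When $q$ is a square, algebraic geometry codes attain the Tsfasman-Vl\u{a}du\c{t}-Zink bound
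\begin{equation}\label{eq:TVZ}
R\ge 1-\delta-\frac{1}{\sqrt q-1},
\end{equation}
which is better than \eqref{eq:GV} on an interval of values of $\delta$ if $q\ge 49$. The problem considered here is whether a strongly explicit family can attain \eqref{eq:TVZ}, or at least exceed \eqref{eq:GV}.

\subsection{Known results}
Polynomial time constructions of codes attaining \eqref{eq:TVZ} were first given in \cite{KTV84,MV84}. After Garcia and Stichtenoth found their optimal towers \cite{GS95,GS96}, Voss and H{\o}holdt \cite{VH97} wrote down bases of Riemann-Roch spaces for the first steps of one of them. For arbitrary levels one has algorithms \cite{SAK01,NOQ12}. The algorithm of Shum {\it et al.} \cite{SAK01} produces a generator matrix with $O(n^3\log^3n)$ operations, and it is still the tool used in recent applications such as \cite{CDG26}.

Narayanan and Weidner \cite{NW19} use products of functions from lower levels of the tower. For a fixed integer $b\ge2$, this reduces the precomputation to $n^{3/b+o(1)}$, but the term $1/(\sqrt q-1)$ in \eqref{eq:TVZ} is multiplied by about $b$. To our knowledge, no strongly explicit family exceeding \eqref{eq:GV} has been known over any field.

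\subsection{Our results}
Our use of automorphism groups is in the spirit of the construction of locally repairable codes by Li, Ma and Xing \cite{LMX17}, which extends \cite{BTV17}. They choose a group $\mG$ of automorphisms in an optimal tower, so that the rational places fall into free orbits. The code is then built from functions of the fixed field and the powers of one function which separates each orbit. We let $\mG$ grow with the level until its fixed field is rational. Powers of a function would now have far too many poles, and we use the $\mG$-orbit of a function in their place.

The resulting matrices can be described without function fields. Let $q=\ell^2$, where $\ell\ge3$ is a power of a prime $p$. Let $m\ge1$ and put
$$\Lambda=\F_\ell[t]/(t^m),\qquad \Lambda'=\F_q[t]/(t^m).$$
For $f=\sum_{j=0}^{m-1}f_jt^j$ with coefficients in a field containing $\F_\ell$, write
$$f^{(i)}=\sum_{j=0}^{m-1}f_j^{\ell^i}t^j,\qquad [f]=f_{m-1}.$$
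Let $\nu$ be the least power of $p$ with $\nu\ge m$, and let $\Tr$ be the trace from $\F_{q^\nu}$ to $\F_q$. Choose $\lambda\in\F_{q^\nu}$ with $\Tr(\lambda)=1$. Put $\Delta(y)=y-y^q$ and
$$\xi=\sum_{j=0}^{m-1}\Delta^{\nu-1-j}(\lambda)\,t^j\in\F_{q^\nu}[t]/(t^m).$$
As $\Delta^{\nu-1}=\Tr$ on $\F_{q^\nu}$, we have $\xi_0=1$ and $\xi^{(2)}=(1-t)\xi$. Define
\begin{eqnarray*}
\mG&=&\{\Gs\in\SL_2(\Lambda):\ \Gs\equiv 1\ ({\rm mod}\ t)\},\\
\mP&=&\{(a,b)\in\Lambda'\times\Lambda':\ a_0\notin\F_\ell,\ b_0=1,\ ab^{(1)}-a^{(1)}b=a_0-a_0^\ell\}.
\end{eqnarray*}
For an integer $\kappa\ge\ell$, let $I_\kappa$ consist of the pairs $(c,0)$ with $c\in\F_\ell$ and the pairs $(0,i)$ with $1\le i\le\kappa-\ell$. Let $M_{m,\kappa}$ be the matrix over $\F_q$ whose entry in row $(\Gs,c,i)\in\mG\times I_\kappa$ and column $(a,b)\in\mP$ is
\begin{equation}\label{eq:entry}
a_0^{\,i}\cdot\Tr\left(\frac{\lambda\,[\xi\xi^{(1)}]}{[(a'-cb')\xi]\,[b'\xi]}\right),\qquad\text{where }\binom{a'}{b'}=\Gs\binom{a}{b}.
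\end{equation}
The denominators do not vanish, by the following observation which we use several times:
\begin{equation}\label{eq:top}
\text{if } y\neq0 \text{ and } y^{(i)}=(1-t)y, \text{ then } [y]\neq0.
\end{equation}
Indeed, the equation gives $y_{j-1}=y_j-y_j^{\ell^i}$. Our main result is the following.

\begin{theorem}\label{thm:1.1}
Let $m\ge1$ and $\ell\le\kappa\le q-2\ell$. Then $M_{m,\kappa}$ is a generator matrix of an $[n,k,d]_q$-code $C_{m,\kappa}$ with
$$n=(q-\ell)\ell^{3m-3},\quad k=\kappa\ell^{3m-3},\quad d\ge(q-2\ell-\kappa)\ell^{3m-3}+(\ell+1)\ell^{2m-2}.$$
In particular, each of these codes satisfies \eqref{eq:TVZ}. Moreover, the following hold.
\begin{itemize}
\item[{\rm (i)}] A parity-check matrix of $C_{m,\kappa}$ is obtained from $M_{m,q-\ell-\kappa}$ by multiplying the column $(a,b)$ by $(a_0^\ell-a_0)^3$.
\item[{\rm (ii)}] For fixed $q$ and $\kappa$, the family is strongly explicit. After a precomputation in time polynomial in $\log n$, each entry costs $O(\log^2n)$ operations in $\F_q$.
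\end{itemize}
\end{theorem}

Two choices of $\kappa$ are of special interest.

\begin{cor}\label{cor:1.2}
Let $q$ be a square prime power.
\begin{itemize}
\item[{\rm (i)}] If $q\ge49$, then there is a strongly explicit family over $\F_q$ with relative distance at least $1/2$ and a fixed rate larger than $1-H_q(1/2)$.
\item[{\rm (ii)}] If $q\ge9$, then there is a strongly explicit family of self-dual codes over $\F_q$ satisfying \eqref{eq:TVZ}.
\end{itemize}
\end{cor}
\begin{proof}
For (i), take $\kappa=(q-3\ell)/2$. Then $\delta\ge1/2$ and $R=\frac12-\frac1{\ell-1}$, while
$$1-H_q(1/2)=\frac12-\frac{\ln(4-4/q)}{4\ln\ell}.$$
For $\ell\ge7$ we have $4\ln\ell/(\ell-1)<1.3<\ln(4-4/q)$, which gives the claim.

For (ii), take $\kappa=(q-\ell)/2$ and fix $\Gb\in\F_q\setminus\F_\ell$. The quotient $(a_0^\ell-a_0)/(\Gb^\ell-\Gb)$ lies in $\F_\ell^*$, so its cube has a square root in $\F_q$. Multiplying the column $(a,b)$ by this square root gives a self-dual code by Theorem \ref{thm:1.1}(i).
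\end{proof}

\subsection{Comparison}
Compared with \cite{SAK01}, the cost of obtaining an entry drops from a power of $n$ to a power of $\log n$. Compared with \cite{NW19}, nothing is lost in the bound \eqref{eq:TVZ}. For example, $q=49$ and $\kappa=14$ give codes of length $42\cdot343^{m-1}$, rate $1/3$ and relative distance larger than $1/2$, whereas $1-H_{49}(1/2)<0.325$. Self-dual codes attaining \eqref{eq:TVZ} were shown to exist by Stichtenoth \cite{St06}, so the new point in Corollary \ref{cor:1.2}(ii) is the formula.

Several ingredients come from earlier work. The function fields are those of Drinfeld modular curves of full level, whose optimality is known \cite{MV84,Ge04}, and the pairing in Section \ref{sec:tower} is the Weil pairing \cite{vdH04}. Freeness of spaces of differentials and Riemann-Roch spaces over the group algebra of a $p$-group was studied by Nakajima \cite{Na85} and K\"ock \cite{Ko04}. Couveignes and Gasnier \cite{CG23} used such freeness, for unramified abelian covers, to encode quickly. Our generators are products of two Eisenstein series of weight one (see \cite{Co97}), a choice suggested by the link between such products and modular symbols found by Borisov and Gunnells \cite{BG01}. The main new step is Lemma \ref{lem:trace}, which computes the trace of such a product and thereby shows that its conjugates are independent. We prove all the properties of the curves that we need.

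Theorem \ref{thm:1.1} gives the rates $\kappa/(q-\ell)$. Adding a fixed table to the formula yields intermediate rates as well.

\begin{prop}\label{prop:1.3}
Let $q=\ell^2\ge49$. The set of rates $R$ for which some strongly explicit family of rate $R$ satisfies \eqref{eq:TVZ} is dense in the interval $\big[\frac{3}{\ell-1},1-\frac1{\ell-1}\big]$.
\end{prop}
The proof is given in the Appendix.

\begin{rmk}
We do not treat non-square $q$. Nor do we obtain short formulas on the Garcia-Stichtenoth towers themselves, although they are also Drinfeld modular \cite{El01}. The construction depends on working with a Galois extension of the rational function field.
\end{rmk}

\section{Preliminaries}
In this section, we recall some facts on function fields and codes, and then study the function fields used in the construction. Throughout, $\Omega$ is an algebraic closure of $\F_q$ and $K=\Omega(x)$.

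\subsection{Function fields and differentials}
Let $E/K$ be a finite Galois extension with group $\mG$, and let $g$ be the genus of $E$. For a place $Q$ of $E$, we write $\ord_Q$ for the normalized valuation and $u(Q)\in\Omega$ for the value of a function $u$ regular at $Q$. Since $\Omega$ is algebraically closed, the stabilizer of $Q$ in $\mG$ is its inertia group, and its order is the ramification index.

The divisor $(dx)$ has degree $2g-2$. For a divisor $D$, put $\mL(D)=\{u\in E^*:(u)\ge-D\}\cup\{0\}$. By the Riemann-Roch theorem, $\dim\mL(D)=\deg D+1-g$ if $\deg D>2g-2$ \cite[Theorem 1.5.17]{St09}.

Write $\Tr_\mG(u)=\sum_{\Gs\in\mG}\Gs(u)$. The residues of a differential of $E$ add up to zero, and for every place $P$ of $K$ one has
\begin{equation}\label{eq:res}
\res_P\big(\Tr_\mG(u)\,dx\big)=\sum_{Q|P}\res_Q(u\,dx),
\end{equation}
see \cite[Chapter II]{Se88}. Multiplying $u$ by powers of a local parameter at $P$, we obtain the following consequence. If $u\,dx$ is regular (resp.\ has at most simple poles) above $P$, then $\Tr_\mG(u)\,dx$ is regular (resp.\ has at most a simple pole) at $P$.

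\subsection{Algebraic geometry codes}\label{sec:AG}
Let $Q_1,\dots,Q_n$ be distinct places outside the support of a divisor $D$ with $\deg D<n$. A nonzero function in $\mL(D)$ vanishes at no more than $\deg D$ of these places. Hence, if $u_1,\dots,u_k\in\mL(D)$ are linearly independent over $\Omega$, then the matrix $(u_i(Q_j))$ has rank $k$, and every nonzero combination of its rows has weight at least $n-\deg D$. If all its entries lie in $\F_q$, it therefore generates an $[n,k,d]_q$-code with $d\ge n-\deg D$.

\subsection{The Drinfeld modular function fields}\label{sec:tower}
Put $s=(x^\ell-x)^{1-\ell}$ and
$$\psi(X)=s(X^\ell-X)^\ell-(X^\ell-X)=X-(1+s)X^\ell+sX^q.$$
This polynomial is $\F_\ell$-linear and separable, and its set of roots is $\F_\ell x+\F_\ell$. Let $V$ be the $\Lambda$-module of all $f\in K^{\rm sep}[t]/(t^m)$ such that
\begin{equation}\label{eq:V}
f-(1+s)f^{(1)}+sf^{(2)}=tf.
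\end{equation}
This means that $\psi(f_0)=0$ and $\psi(f_j)=f_{j-1}$ for $j\ge1$. Thus $f\mapsto[f]$ is a bijection from $V$ onto the $q^m$ roots of the $m$-th iterate of $\psi$. The map $f\mapsto f_0$ identifies $V/tV$ with $\F_\ell x+\F_\ell$. By counting, any $v,w\in V$ with $v_0=x$ and $w_0=1$ form a $\Lambda$-basis of $V$. Let $E$ be the Galois extension of $K$ generated by the coefficients of the elements of $V$.

Define an alternating $\Lambda$-bilinear pairing on $V$ by
$$\pair{f,h}=\frac{fh^{(1)}-f^{(1)}h}{x-x^\ell}.$$
By \eqref{eq:V}, the numerator $\omega$ satisfies $s\omega^{(1)}=(1-t)\omega$. Since $s(x-x^\ell)^{\ell-1}=1$, we get
\begin{equation}\label{eq:pair}
\pair{f,h}^{(1)}=(1-t)\pair{f,h}.
\end{equation}
Hence the coefficients of $\pair{f,h}$ are constants. Both $\pair{v,w}$ and $\xi\xi^{(1)}$ solve \eqref{eq:pair} and have constant term $1$, so their quotient lies in $1+t\Lambda$. After rescaling $w$, we may and do assume that
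$$v_0=x,\qquad w_0=1,\qquad\pair{v,w}=\xi\xi^{(1)}.$$
The group $\Gal(E/K)$ acts faithfully on $V$, trivially modulo $t$, and it preserves the pairing. By means of the basis $v,w$, we regard it as a subgroup of $\mG$. Note that $|\mG|=\ell^{3m-3}$.

We call the places of $E$ lying over $x=\infty$ or over $x=c\in\F_\ell$ the cusps. For $0\neq\Gb\in\Lambda$, let $\deg\Gb$ be the degree of its representative of degree less than $m$.

\begin{lemma}\label{lem:cusp}
Let $Q$ be a place of $E$ over $x=\infty$. There is a basis $v^*,w^*$ of $V$ with $v^*_0=x$ and $w^*_0=1$ which has the following properties.
\begin{itemize}
\item[{\rm (i)}] The coefficients of $w^*$ are regular at $Q$, and $w^*(Q)=\pair{v^*,w^*}$.
\item[{\rm (ii)}] For $\Gb,\Gg\in\Lambda$, not both zero, $\ord_Q[\Gb v^*+\Gg w^*]$ equals $-\ell^{\deg\Gb}$ if $\Gb\neq0$, and equals $0$ if $\Gb=0$.
\item[{\rm (iii)}] The inertia group of $Q$ has order $\ell^{m-1}$. It consists of the maps $v^*\mapsto v^*+\Gg w^*$, $w^*\mapsto w^*$ with $\Gg\in t\Lambda$.
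\item[{\rm (iv)}] We have $\ord_Q(dx)=-2$ and $\res_Q(dx/[v^*])=-1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $|\cdot|$ be an absolute value at $Q$, so that $|x|>1$ and $|s|=|x|^{\ell-q}$. If $|y|\le|x|$, then the Newton polygon of $\psi(X)-y$ has a vertex at $X^\ell$. It shows that there is a root of absolute value $|y|^{1/\ell}$ when $|y|>1$, and a root of absolute value at most $1$ when $|y|\le1$. Starting from $x$ and from $1$, we obtain $v^*,w^*\in V$ with
$$|v^*_j|=|x|^{1/\ell^j},\qquad|w^*_j|\le1\qquad(0\le j<m).$$
All coefficients of $v^*$ and of $v^{*(1)}-x^\ell$ have absolute value at most $|x|$. Therefore $\pair{v^*,w^*}$ and $-x^\ell w^*/(x-x^\ell)$ have the same value at $Q$. This proves (i).

By (i), \eqref{eq:pair} and \eqref{eq:top}, we have $|[\Gg w^*]|=1$ for $\Gg\neq0$. Since $[\Gb v^*]=\sum_j\Gb_jv^*_{m-1-j}$, it follows that
\begin{equation}\label{eq:abs}
|[\Gb v^*+\Gg w^*]|=|x|^{\ell^{\deg\Gb}/\ell^{m-1}}\qquad(\Gb\neq0).
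\end{equation}
In particular, the ramification index is at least $\ell^{m-1}$. The inertia group preserves the set of $f\in V$ with $[f]$ regular at $Q$, which is $\Lambda w^*$. It also preserves values at $Q$, and these distinguish the elements of $\Lambda w^*$. So it fixes $w^*$. There are just $\ell^{m-1}$ elements of $\mG$ which fix $w^*$, namely those listed in (iii). This proves (iii). Thus $\ord_Q(x)=-\ell^{m-1}$, and (ii) follows from \eqref{eq:abs}.

Differentiating $\psi(v_j^*)=v^*_{j-1}$ for $j\ge1$ gives
$$\frac{dv^*_{j-1}}{dx}=\frac{dv^*_j}{dx}-\frac{(v_j^*)^q-(v_j^*)^\ell}{(x^\ell-x)^\ell}.$$
The last fraction has absolute value at most $|x|^{\ell-q}<1$. By induction, $d[v^*]/dx$ takes the value $1$ at $Q$. As $[v^*]$ has a simple pole at $Q$, we obtain (iv).
\end{proof}

The lemma also describes the cusps over $x=c\in\F_\ell$. Put $x'=1/(x-c)$. The polynomial attached to $x'$ in place of $x$ is $x'\psi(X/x')$, because both polynomials have degree $q$, linear coefficient $1$ and set of roots $\F_\ell x'+\F_\ell$. Hence Lemma \ref{lem:cusp} applies to these places with $x'$ and $x'V$ in place of $x$ and $V$.

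The global properties of $E$ are collected in the next proposition.

\begin{prop}\label{prop:E}
\begin{itemize}
\item[{\rm (i)}] If $Q$ is not a cusp, then $Q$ is unramified over $K$, and $[f]$ is a unit at $Q$ for all $0\neq f\in V$.
\item[{\rm (ii)}] $\Gal(E/K)=\mG$.
\item[{\rm (iii)}] Put $e=\ell^{m-1}$. There are $\ell^{2m-2}$ cusps over each point of $\F_\ell\cup\{\infty\}$. The order of $dx$ is $-2$ at the cusps over $\infty$, is $2e-2$ at the other cusps, and is $0$ elsewhere. Hence $g=1+\ell|\mG|-(\ell+1)\ell^{2m-2}$.
\item[{\rm (iv)}] The places $Q$ with $x(Q)\in\F_q\setminus\F_\ell$ correspond bijectively to the pairs $(a,b)\in\mP$, by $v(Q)=a\xi$ and $w(Q)=b\xi$. Their number is $(q-\ell)|\mG|$.
\item[{\rm (v)}] There is an automorphism $\varphi$ of $E$ which fixes $x$, raises constants to the $q$-th power and acts on $V$ as multiplication by $1-t$. It commutes with $\mG$. If $Q$ is as in {\rm (iv)} and $u$ is regular at $Q$, then $(\varphi u)(Q)=u(Q)^q$.
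\end{itemize}
\end{prop}
\begin{proof}
(i) Here $s$ is a unit at $Q$. So the $m$-th iterate of $\psi$ has regular coefficients, a unit as leading coefficient, and linear coefficient $1$. Its nonzero roots are therefore units. Consequently $f\mapsto f(Q)$ is injective on $V$, and the inertia group is trivial.

(ii) Let $\mG_j$ be the group of elements of $\mG$ congruent to $1$ modulo $t^j$. For $1\le j<m$, the quotient $\mG_j/\mG_{j+1}$ is the additive group of $2\times2$ matrices of trace zero over $\F_\ell$. Apply Lemma \ref{lem:cusp}(iii) to cusps over $\infty$, $0$ and $1$. It shows that the image of $\Gal(E/K)\cap\mG_j$ in this quotient contains all $\F_\ell$-multiples of three nonzero nilpotent matrices, whose images are spanned by $1$, $x$ and $x-1$ respectively. These three matrices span the matrices of trace zero. As this holds for every $j$, we get (ii).

(iii) The number of cusps follows from (ii) and Lemma \ref{lem:cusp}(iii). The orders follow from (i), Lemma \ref{lem:cusp}(iv) and $dx=-dx'/x'^2$. Adding them up gives $2g-2$.

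(iv) Let $x(Q)=\Ga\in\F_q\setminus\F_\ell$. Then $s(Q)=-1$, so \eqref{eq:V} becomes $f(Q)^{(2)}=(1-t)f(Q)$. Thus $a=v(Q)/\xi$ and $b=w(Q)/\xi$ lie in $\Lambda'$, with $a_0=\Ga$ and $b_0=1$. Evaluating $\pair{v,w}=\xi\xi^{(1)}$ at $Q$ shows that $(a,b)\in\mP$. If $Q$ and $\Gs^{-1}(Q)$ give the same pair, then $\Gs v-v$ and $\Gs w-w$ vanish at $Q$, and so $\Gs=1$ by (i). Hence the $|\mG|$ places over $\Ga$ give distinct pairs.

It remains to count $\mP$. Since $bb^{(1)}\in\Lambda$, solving the defining equation for $a/b$ shows that the elements of $\mP$ are the pairs
\begin{equation}\label{eq:param}
\big(\Ga/b^{(1)}+rb,\ b\big),\qquad\Ga\in\F_q\setminus\F_\ell,\quad b\in1+t\Lambda',\quad r\in t\Lambda.
\end{equation}
For each $\Ga$ there are $q^{m-1}\ell^{m-1}=|\mG|$ of them.

(v) The automorphism of $K$ which fixes $x$ and raises constants to the $q$-th power fixes $\psi$, so it extends to $E$. An extension maps $v,w$ to a pair with constant terms $x,1$ and with pairing $\pair{v,w}^{(2)}=(1-t)^2\pair{v,w}$. The pair $(1-t)v,(1-t)w$ has the same properties, so the two pairs differ by an element of $\mG$. By (ii), a suitable extension $\varphi$ acts on $V$ as the scalar $1-t$. It then commutes with $\mG$.

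Let $Q$ be as in (iv). Applying $\varphi$ to $v-v(Q)$ shows that $(1-t)v$ takes the value $v(Q)^{(2)}=(1-t)v(Q)$ at $\varphi(Q)$. The same holds for $w$, so $\varphi(Q)=Q$ by (iv). Applying $\varphi$ to $u-u(Q)$ gives the last assertion.
\end{proof}

From now on we identify $\mP$ with the set of places in Proposition \ref{prop:E}(iv). Since $(1-t)^\nu=1$, every element of $E$ is fixed by a power of $\varphi$. By Galois descent, the fixed field $T_m$ of $\varphi$ is a function field with full constant field $\F_q$, and $E=\Omega\otimes_{\F_q}T_m$. The places in $\mP$ are rational places of $T_m$, and $|\mP|/g\to\ell-1$ as $m\to\infty$. So the function fields $T_m$ are asymptotically optimal.

\section{Construction of closed-form codes}
This section is devoted to the proof of Theorem \ref{thm:1.1}. We begin with a general way to obtain generator matrices from orbits of functions, and then find suitable functions in $T_m$.

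\subsection{Construction of codes via automorphism groups}
For a $p$-group in characteristic $p$, independence of orbits can be read off from traces. This is the classical criterion for normal bases \cite{CO81}, and we include the short proof.

\begin{theorem}\label{thm:3.1}
Let $\mH$ be a finite $p$-group of $\Omega$-automorphisms of $E$, and let $D$ be an $\mH$-invariant divisor. Let $u_1,\dots,u_r\in\mL(D)$ be such that $\Tr_\mH(u_1),\dots,\Tr_\mH(u_r)$ are linearly independent over $\Omega$. Then the $r|\mH|$ functions $\Gs(u_i)$ with $\Gs\in\mH$ are linearly independent elements of $\mL(D)$.

If moreover $\deg D<n$ and these functions take values in $\F_q$ at $n$ places outside the support of $D$, then the matrix of their values generates an $[n,r|\mH|,d]_q$-code with $d\ge n-\deg D$.
\end{theorem}
\begin{proof}
Consider the homomorphism of $\Omega[\mH]$-modules $\Omega[\mH]^r\to\mL(D)$ which maps the $i$-th basis vector to $u_i$. Every nonzero representation of a $p$-group in characteristic $p$ has a nonzero fixed vector. So a nonzero kernel would contain a nonzero vector $(c_1N,\dots,c_rN)$, where $c_i\in\Omega$ and $N=\sum_{\Gs\in\mH}\Gs$. Its image is $\sum_ic_i\Tr_\mH(u_i)\neq0$, a contradiction. The second assertion follows from Section \ref{sec:AG}.
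\end{proof}

\subsection{Riemann-Roch bases from asymptotically optimal function fields}
Let $B$ be the sum of all cusps, and let $(x)_\infty$ be the pole divisor of $x$ in $E$. For $j\ge0$, consider the $\mG$-invariant divisor
$$D_j=(dx)+B+j(x)_\infty.$$
It is supported on the cusps. By Proposition \ref{prop:E}(iii) and the Riemann-Roch theorem,
\begin{equation}\label{eq:dim}
\deg D_j=(2\ell+j)|\mG|-(\ell+1)\ell^{2m-2},\qquad\dim\mL(D_j)=(\ell+j)|\mG|.
\end{equation}
A function $u$ lies in $\mL(D_0)$ if and only if $u\,dx$ is regular outside the cusps and has at most simple poles at the cusps.

\begin{lemma}\label{lem:trace}
Let $c\in\F_\ell$, and let $f,h\in V$ satisfy $f_0=x-c$ and $h_0=1$. Then the function
$$F_{f,h}=\frac{[\pair{f,h}]}{[f]\,[h]}$$
lies in $\mL(D_0)$, and $\Tr_\mG(F_{f,h})=1/(x-c)$.
\end{lemma}
\begin{proof}
Write $F=F_{f,h}$. The pairing $\pair{f,h}$ has constant term $1$, so the numerator of $F$ is a nonzero constant by \eqref{eq:pair} and \eqref{eq:top}. By Proposition \ref{prop:E}(i), the differential $F\,dx$ is regular outside the cusps.

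Let $Q$ be a cusp over $c'\in\F_\ell$ and put $x'=1/(x-c')$. Up to a constant factor,
$$F\,dx=\frac{dx'}{[x'f]\,[x'h]}.$$
The constant terms of $x'h$ and $x'f$ are $x'$ and $1+(c'-c)x'$. By Lemma \ref{lem:cusp}(ii), the function $[x'h]$ has a pole at $Q$. The function $[x'f]$ does not vanish at $Q$, and it has a pole there if $c'\neq c$. Since $\ord_Q(dx')=-2$, the differential $F\,dx$ has at most a simple pole at $Q$, and it is regular at $Q$ if $c'\neq c$.

Now let $Q$ be a cusp over $\infty$. With the basis of Lemma \ref{lem:cusp}, write
$$f=\Gb v^*+\Gg w^*,\qquad h=\Gb'v^*+\Gg'w^*.$$
Comparing constant terms gives $\Gb\equiv\Gg'\equiv1\pmod t$. By Lemma \ref{lem:cusp}(ii), we have $\ord_Q(F)\ge1$, with equality if and only if
\begin{equation}\label{eq:special}
\Gb=1\quad\text{and}\quad\Gb'=0.
\end{equation}
Thus $F\,dx$ has a simple pole at $Q$ if \eqref{eq:special} holds, and is regular at $Q$ otherwise. This proves that $F\in\mL(D_0)$.

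We claim that \eqref{eq:special} holds at exactly one cusp over $\infty$. By Lemma \ref{lem:cusp}(i) and (ii), there is a unique $w_Q\in V$ whose coefficients are regular at $Q$ and which satisfies $w_Q(Q)=\pair{f,h}$. It lies in $\Lambda w^*$ and has constant term $1$. If $\Gb'=0$, then
$$\pair{f,h}=\Gb\Gg'\pair{v^*,w^*}=\Gb\,h(Q).$$
Hence \eqref{eq:special} is equivalent to $h=w_Q$. By uniqueness, $w_{\Gs(Q)}=\Gs(w_Q)$ for all $\Gs\in\mG$. The group $\mG$ is transitive on the $\ell^{2m-2}$ elements of $V$ with constant term $1$, and there are $\ell^{2m-2}$ cusps over $\infty$. Therefore $Q\mapsto w_Q$ is a bijection between these two sets, and the claim follows.

At the cusp with $w_Q=h$, the function $[\pair{f,h}]/[h]$ takes the value $1$, and $[f]-[v^*]$ is regular. So $\res_Q(F\,dx)=-1$ by Lemma \ref{lem:cusp}(iv). By \eqref{eq:res}, the differential $\Tr_\mG(F)\,dx$ of $K$ is regular outside $c$ and $\infty$, has at most simple poles there, and has residue $-1$ at $\infty$. The only such differential is $dx/(x-c)$.
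\end{proof}

To obtain functions defined over $\F_q$, we put
$$\Phi_c=\sum_{i=0}^{\nu-1}\varphi^i\big(\lambda F_{v-cw,\,w}\big)=\sum_{i=0}^{\nu-1}\lambda^{q^i}F_{(1-t)^i(v-cw),\,(1-t)^iw}\qquad(c\in\F_\ell).$$
As $\varphi^\nu$ fixes $\lambda$, $x$ and $V$, we have $\Phi_c\in T_m$.

\begin{theorem}\label{thm:3.3}
Let $\kappa\ge\ell$. Then the functions $x^i\Gs(\Phi_c)$ with $\Gs\in\mG$ and $(c,i)\in I_\kappa$ form a basis of $\mL(D_{\kappa-\ell})$. Their values at the places of $\mP$ are the entries \eqref{eq:entry} of $M_{m,\kappa}$.
\end{theorem}
\begin{proof}
Lemma \ref{lem:trace} applies to each term of $\Phi_c$. Hence $\Phi_c\in\mL(D_0)$ and
$$\Tr_\mG(\Phi_c)=\frac{\Tr(\lambda)}{x-c}=\frac1{x-c}.$$
So the $\kappa$ functions $x^i\Phi_c$ with $(c,i)\in I_\kappa$ lie in $\mL(D_{\kappa-\ell})$. Their traces are the functions $1/(x-c)$ for $c\in\F_\ell$ and $x^{i-1}$ for $1\le i\le\kappa-\ell$, which are linearly independent. By Theorem \ref{thm:3.1}, their $\kappa|\mG|$ conjugates are linearly independent. They form a basis by \eqref{eq:dim}.

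Let $\Gs$ be the automorphism which multiplies the column vector $(v,w)^T$ by a given matrix in $\mG$. At the place $Q=(a,b)$ we have $x(Q)=a_0$, $(\Gs v)(Q)=a'\xi$ and $(\Gs w)(Q)=b'\xi$, in the notation of \eqref{eq:entry}. Moreover, $\pair{\Gs v-c\Gs w,\Gs w}=\xi\xi^{(1)}$. By Proposition \ref{prop:E}(v),
$$\Gs(\Phi_c)(Q)=\sum_{i=0}^{\nu-1}\left(\frac{\lambda\,[\xi\xi^{(1)}]}{[(a'-cb')\xi]\,[b'\xi]}\right)^{q^i},$$
which gives \eqref{eq:entry}.
\end{proof}

\begin{rmk}
For $m=1$ the group $\mG$ is trivial, the basis consists of $1/(x-c)$ and $x^{i-1}$, and $C_{1,\kappa}$ is a generalized Reed-Solomon code.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:1.1}}
We can now derive the main result.
\begin{proof}
By Proposition \ref{prop:E}(iv), the length is $n=(q-\ell)|\mG|$. From \eqref{eq:dim} we get
$$n-\deg D_{\kappa-\ell}=(q-2\ell-\kappa)|\mG|+(\ell+1)\ell^{2m-2}>0.$$
The dimension and the bound on $d$ now follow from Theorems \ref{thm:3.1} and \ref{thm:3.3}. In particular,
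$$\frac kn+\frac dn>\frac{q-2\ell}{q-\ell}=1-\frac1{\sqrt q-1}.$$

(i) Put $j=\kappa-\ell$ and $j'=q-2\ell-\kappa$, so that $j+j'=q-3\ell$. For $u\in\mL(D_j)$ and $u'\in\mL(D_{j'})$, consider
$$\omega=uu'\,\frac{(x^\ell-x)^3}{x^q-x}\,dx.$$
We use Proposition \ref{prop:E}(iii). At a cusp over $c\in\F_\ell$, the order of $\omega$ is at least $2(1-2e)+2e+(2e-2)=0$. At a cusp over $\infty$, it is at least $(1-je)+(1-j'e)+(q-3\ell)e-2=0$. So the poles of $\omega$ lie in $\mP$, and they are simple. The residue theorem yields
$$\sum_{Q=(a,b)\in\mP}(a_0^\ell-a_0)^3\,u(Q)\,u'(Q)=0.$$
Thus the rescaled matrix $M_{m,q-\ell-\kappa}$ is orthogonal to $C_{m,\kappa}$. Its rank is $n-k$, so it is a parity-check matrix.

(ii) We have $m=O(\log n)$ and $\nu<pm$. The field $\F_{q^\nu}$ can be constructed deterministically in time polynomial in $m$ \cite{Sh90}. Some element of an $\F_q$-basis has nonzero trace, and rescaling it gives $\lambda$. We then store $\xi$, the constant $\lambda[\xi\xi^{(1)}]$ and the linear form $\Tr$.

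Columns are indexed by the triples $(\Ga,b,r)$ in \eqref{eq:param}. Elements of $\mG$ are indexed by their entries $\Gs_{11}\in1+t\Lambda$ and $\Gs_{12},\Gs_{21}\in t\Lambda$, since $\Gs_{22}=(1+\Gs_{12}\Gs_{21})/\Gs_{11}$. Evaluating \eqref{eq:entry} takes a bounded number of operations in $\Lambda'$, two $\F_q$-linear combinations of the $m$ coefficients of $\xi$, a bounded number of operations in $\F_{q^\nu}$, and one trace. Each of these costs $O(m^2)$ operations in $\F_q$.
\end{proof}

\section*{Appendix}
In this appendix we prove Proposition \ref{prop:1.3}.
\begin{proof}
Fix an integer $\kappa$ with $3\ell\le\kappa<q-2\ell$ and a real number $\theta\in(0,1)$. Let $m_0$ be a large fixed integer, and put
$$j=\kappa-\ell\ge2\ell,\qquad n_0=\ell^{3m_0-3},\qquad r=\lfloor\theta n_0\rfloor.$$
For $m\ge m_0$, let $\mH$ be the group of elements of $\mG$ congruent to $1$ modulo $t^{m_0}$. It has index $n_0$. Truncating $v$, $w$ and $\xi$ modulo $t^{m_0}$ identifies the fixed field of $\mH$ in $T_m$ with $T_{m_0}$.

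Let $\nu_0$ be the least power of $p$ with $\nu_0\ge m_0$. The trace from $\F_{q^\nu}$ to $\F_{q^{\nu_0}}$ is $\Delta^{\nu-\nu_0}$. We choose $\lambda$, by linear algebra, so that this trace is a fixed element of absolute value of $\Tr$ equal to $1$ in the sense that its own trace to $\F_q$ is $1$. Then $\xi$ modulo $t^{m_0}$ does not depend on $m$. Hence neither does $T_{m_0}$, together with the labels $(a,b)$ of its places.

The genus $g_0$ of $T_{m_0}$ is less than $\ell n_0$. So for large $m_0$ there is a place $A$ of $T_{m_0}$ of degree $r$ \cite[Corollary 5.2.10]{St09}. We may assume that $r$ is larger than the number $(\ell+1)\ell^{2m_0-2}$ of cusps of level $m_0$. Then $A$ does not lie over any point of $\F_q\cup\{\infty\}$.

In $T_{m_0}$, the divisor $j(x)_\infty$ has degree $jn_0>2g_0-2$. By the Riemann-Roch theorem, there are functions $u_1,\dots,u_r\in T_{m_0}$ in $\mL(j(x)_\infty+A)$ such that every nontrivial $\F_q$-linear combination of them has a pole at $A$. Let $S$ be a set of coset representatives of $\mH$ in $\mG$, and put $\Psi=\sum_{\Gs\in S}\Gs(\Phi_0)$. Then $\Psi\in\mL(D_0)$ and $\Tr_\mH(\Psi)=1/x$.

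Let $D$ be the sum of $D_j$ and the conorm of $A$ in $E$. The space $\mL(D)$ contains the $\kappa n_0+r$ functions
$$x^i\Gs(\Phi_c)\quad(\Gs\in S,\ (c,i)\in I_\kappa),\qquad u_1\Psi,\dots,u_r\Psi.$$
The $\mH$-traces of the functions in the first group are regular at $A$, and they are linearly independent by Theorem \ref{thm:3.3}. The $\mH$-traces of the others are $u_1/x,\dots,u_r/x$. So all these traces are linearly independent over $\F_q$. As they lie in $T_m$, they are linearly independent over $\Omega$.

Since $\kappa<q-2\ell$, we have $\deg D=\deg D_j+r|\mH|<n$. Theorem \ref{thm:3.1}, applied to $\mH$ and the places of $\mP$, gives a code with
$$k=\kappa|\mG|+r|\mH|,\qquad d\ge n-\deg D_j-r|\mH|.$$
The lower bound for $k+d$ is the same as in Theorem \ref{thm:1.1}, so this code satisfies \eqref{eq:TVZ}.

The value of $u_i$ at $(a,b)$ depends only on $(a,b)$ modulo $t^{m_0}$, and can be read from a fixed table. The value of a conjugate of $\Psi$ is a sum of $n_0$ entries of $M_{m,\kappa}$. Thus the family is strongly explicit. Its rate is $(\kappa+r/n_0)/(q-\ell)$, which tends to $(\kappa+\theta)/(q-\ell)$ as $m_0\to\infty$. Letting $\kappa$ and $\theta$ vary completes the proof.
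\end{proof}

\end{document}
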